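\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Varieties with finitely many orbits]{Smooth projective varieties with \\ finitely many orbits are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate the birational type of a smooth projective variety in characteristic zero to the orbits of a split connected linear algebraic group acting on it. The group need be neither reductive nor solvable. We show that the variety is birational to the product of a projective space with a variety whose dimension is the modality of the action. In particular, it is rational when there are finitely many orbits. We also obtain rationality criteria over non-closed fields for unipotent actions and for actions with a single closed orbit.
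\end{abstract}

\maketitle

\section*{Introduction}

A variety $X$ is almost homogeneous if a connected linear algebraic group $G$ acts on it with a dense orbit. Over the complex numbers such a variety is unirational, and it is a classical problem to decide when it is rational. By Rosenlicht \cite{Ro56}, this is always so if $G$ is solvable: every $G$-variety is then birational to the product of its rational quotient with a projective space. For other groups a dense orbit is not enough. Indeed, Saltman's counterexamples to Noether's problem \cite{Sa84} yield finite subgroups $\Gamma\subset\mathrm{SL}_{N}$ for which the smooth projective equivariant completions of $\mathrm{SL}_{N}/\Gamma$ are not even stably rational.

One is led to ask whether a smooth projective variety with \emph{finitely many} orbits is rational. For reductive $G$, the answer is positive by the theorem of Bia\l ynicki-Birula \cite{BB73}, because a general dominant one-parameter subgroup has an open cell centered at an isolated fixed point of a Borel subgroup. For arbitrary $G$ this argument breaks down, since the maximal torus may be too small, and no analogue of the cell decomposition is known for the unipotent radical. The simplest instance of the difficulty is a $\mathbb{G}_{a}$-action with a single fixed point. The Hodge numbers $h^{p,q}$ then vanish for $p\neq q$ by Carrell and Lieberman \cite{CL73}. Rationality is in this case the essential content of a conjecture of Carrell, see \cite{Ca02}, which Hwang \cite{Hw96} established in dimension at most four.

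We answer the question for all connected linear groups. The natural invariant is the \emph{modality} of the action \cite{PV94}, that is, the largest number of parameters in a family of orbits. It vanishes exactly when there are finitely many orbits. Let $k$ be a field of characteristic zero, and call a connected linear algebraic $k$-group \emph{split} if it has a split maximal torus. Our first result says that on smooth projective varieties, Rosenlicht's theorem holds for every split group once the dimension of the rational quotient is replaced by the modality.

\begin{thm}\label{thm:A}
Let $X$ be a smooth projective geometrically integral $k$-variety of dimension $n$, on which a split connected linear algebraic $k$-group $G$ acts with modality $m$. Then $X$ is birational to $W\times\mathbb{P}_{k}^{n-m}$ for some $k$-variety $W$ of dimension $m$. In particular:

1) If $G_{\bar k}$ has finitely many orbits on $X_{\bar k}$, then $X$ is $k$-rational.

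2) If $k$ is algebraically closed, $X$ is unirational (for instance, almost homogeneous) and $m\leq2$, then $X$ is rational.
\end{thm}

The proof does not exhibit a parametrization. It uses an additive invariant of varieties of dimension at most $n$ whose value on a smooth projective $n$-fold is its birational class. This invariant is not new. It refines the stable birational invariant of Larsen and Lunts \cite{LL03}, and it comes from the work of Bittner \cite{Bi04}, Kontsevich and Tschinkel \cite{KT19}, and Nicaise and Ottem \cite{NO21}. We observe that it is unchanged on passing to the fixed locus of a maximal unipotent subgroup, however singular this locus is. Localization of additive invariants to fixed loci goes back to \cite{BB73b}. We then compute the invariant of the fixed locus by means of the residual torus action.

The unipotent part of the argument requires no splitting hypothesis, and so it applies to twisted forms as well.

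\begin{thm}\label{thm:B}
For a smooth projective geometrically integral $k$-variety $X$ of dimension $n$, the following hold:

1) Let $U$ be a unipotent $k$-group acting on $X$, and let $d$ be the dimension of its reduced fixed locus $X^{U}$. Then $X$ is birational to $W\times\mathbb{P}_{k}^{n-d}$ for some $k$-variety $W$ of dimension $d$. If $X^{U}$ is smooth, one can take $W=X^{U}$. If $X^{U}$ is finite, then $X$ is $k$-rational.

2) Let $G$ be a connected linear algebraic $k$-group acting on $X$, not necessarily split. If $X_{\bar k}$ has a unique closed orbit and this orbit contains a $k$-point, then $X$ is $k$-rational.
\end{thm}

Carrell's conjecture corresponds to the case of a single vector field, see Remark \ref{rem:carrell}. The hypotheses of Theorem \ref{thm:B} are not inherited by one-dimensional subgroups (Example \ref{ex:quadric}).

Section 1 gathers the facts we need on group actions and on weak factorization. In Section 2 we construct the additive invariant and prove its localization property. Theorem \ref{thm:A} is proved in Section 3. Section 4 contains the proof of Theorem \ref{thm:B} and examples showing the role of the hypotheses.

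\section{Preliminaries}

Throughout, $k$ is a field of characteristic zero with algebraic closure $\bar k$.

\subsection{Notation and conventions}

An \emph{algebraic set} is a reduced quasi-projective $k$-scheme, and a \emph{$k$-variety} is an irreducible algebraic set. Closed subsets and fixed loci carry their reduced structure. Birational maps are defined over $k$. We write $\mathbb{P}(M)$ for the space of lines in a vector space $M$.

An action of a connected linear algebraic group $G$ on an algebraic set $V$ is \emph{linear} if $V$ is equivariantly isomorphic to a $G$-stable locally closed subset of $\mathbb{P}(M)$ for some finite-dimensional $G$-module $M$. Every action on a normal quasi-projective variety is linear \cite{Su74}, and hence so is its restriction to any stable locally closed subset.

\begin{defn}
The \emph{modality} of an action of $G$ on $V$ is the maximum of the transcendence degrees over $\bar k$ of the fields of invariants $\bar k(Z)^{G_{\bar k}}$, where $Z$ runs through the irreducible closed $G_{\bar k}$-stable subsets of $V_{\bar k}$.
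\end{defn}

By Rosenlicht's theorem \cite{Ro56}, each such $Z$ has a dense stable open subset admitting a geometric quotient, and the dimension of this quotient is the above transcendence degree.

\subsection{Orbits of additive groups, tori and Borel subgroups}

The next two lemmas are classical. We recall their proofs.

\begin{lem}\label{lem:open}
Let $V$ be a $k$-variety.
\begin{enumerate}
\item If $\mathbb{G}_{a}$ acts linearly and non-trivially on $V$, then $V$ has a dense stable open subset isomorphic to $Q\times\mathbb{A}^{1}$ for some $k$-variety $Q$.
\item If a split torus $T$ acts linearly on $V$, then $V$ has a dense stable open subset isomorphic to $Q\times\mathbb{G}_{m}^{r}$, with $r\geq0$, on which the geometric $T$-orbits are the fibers of the projection to $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar V$ be the closure of $V$ in $\mathbb{P}(M)$. In the homogeneous coordinate ring of $\bar V$, the elements of a fixed large degree which vanish on $\bar V\setminus V$ form a nonzero module over the group. This module contains an eigenvector $s$, and $\{s\neq0\}$ is a dense stable affine open subset of $V$. So we may assume that $V=\mathrm{Spec}(A)$.

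In case (1), the action is given by a nonzero locally nilpotent derivation $\partial$ of $A$. Choose $f\in A$ with $a=\partial f\neq0$ and $\partial a=0$. Then $\partial(f/a)=1$ in $A[1/a]$, so $A[1/a]$ is a polynomial ring in $f/a$ over the kernel of $\partial$.

In case (2), $A$ is graded by the character group of $T$. After inverting a finite set of nonzero homogeneous generators, the degrees which occur form a subgroup $\Lambda$, and each of them is the degree of a unit. Choosing such units for a basis of $\Lambda$ gives a graded isomorphism $A\cong A_{0}\otimes_{k}k[\Lambda]$. The torus $T$ surjects onto $\mathrm{Spec}(k[\Lambda])$, which proves the assertion on orbits.
\end{proof}

A split connected linear algebraic group $G$ has a Borel subgroup $B=T\ltimes U$ defined over $k$, where $T$ is a split torus and $U$ is a maximal unipotent subgroup of $G$.

\begin{lem}\label{lem:horo}
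Assume that $k=\bar k$, and let $O$ be a homogeneous space of $G$. Then $O^{U}$ is either empty or a single $T$-orbit.
\end{lem}

\begin{proof}
The set $O^{U}$ is $T$-stable. Let $x$ and $y=gx$ be two of its points, and let $H$ be the identity component of the stabilizer of $x$. Both $U$ and $g^{-1}Ug$ are maximal unipotent subgroups of $H$, so $g^{-1}Ug=hUh^{-1}$ for some $h\in H$. Thus $gh$ lies in the normalizer of $U$ in $G$, which is $B$. It follows that $y=ghx\in Bx=Tx$.
\end{proof}

\subsection{Good completions}\label{subsec:wf}

A \emph{good completion} of a smooth $k$-variety $V$ is a smooth projective $k$-variety $\bar V$ containing $V$ as the complement of a simple normal crossing divisor $D=\sum_{i\in S}D_{i}$. For $I\subset S$ we put $D_{I}=\bigcap_{i\in I}D_{i}$, with $D_{\emptyset}=\bar V$. A smooth closed subvariety $C\subset\bar V$ \emph{has normal crossings with $D$} if, near every point, $C$ and the $D_{i}$ are defined by subsets of one regular system of parameters. We use two results.

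\begin{enumerate}
\item[(a)] (Hironaka \cite{Hi64}.) Good completions exist. Given a smooth closed subvariety $Z\subset V$, there is one in which the closure of $Z$ is smooth and has normal crossings with $D$.
\item[(b)] (Weak factorization, \cite[Theorem 0.3.1 and the remarks following it]{AKMW}; see also \cite{Bi04}.) Any two good completions of $V$ are joined by a chain of good completions in which each step, in one direction or the other, is the blow-up of a smooth irreducible center contained in the boundary and having normal crossings with it.
\end{enumerate}

\section{A birational Euler characteristic and its localization}

We fix an integer $n\geq0$. All algebraic sets in this section have dimension at most $n$.

\subsection{Construction}

Proposition \ref{prop:beta} below is known, see \cite{Bi04,KT19,NO21}. We include a proof because our applications depend on the dimension never exceeding $n$.

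\begin{notation}\label{not:bir}
Let $\mathcal{B}_{n}$ be the free abelian group on the set of birational classes of $n$-dimensional $k$-varieties. For a $k$-variety $Y$, let $\langle Y\rangle\in\mathcal{B}_{n}$ be the class of $Y\times\mathbb{P}_{k}^{n-\dim Y}$. For a smooth algebraic set $Y$, let $\langle Y\rangle$ be the sum of the classes of its connected components. Thus $\langle\emptyset\rangle=0$, and $\langle Y'\rangle=\langle Y\rangle$ whenever $Y'\to Y$ is a Zariski locally trivial bundle with nonempty projective spaces as fibers.

For $0\leq d\leq n$, let $\mathcal{B}_{n}^{d}\subset\mathcal{B}_{n}$ be the subgroup generated by the classes $\langle Y\rangle$ with $\dim Y\leq d$. It is spanned by a subset of the given basis. Hence, for a $k$-variety $X$ of dimension $n$,
\begin{equation}\label{eq:filtration}
\langle X\rangle\in\mathcal{B}_{n}^{d}\iff X\text{ is birational to }W\times\mathbb{P}_{k}^{n-d}\text{ for some }W\text{ of dimension }d.
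\end{equation}
Finally, for a good completion $(\bar V,D)$ we put
\[
\beta(\bar V,D)=\sum_{I\subset S}(-1)^{|I|}\langle D_{I}\rangle\in\mathcal{B}_{n}.
\]
\end{notation}

\begin{lem}\label{lem:blowup}
Let $C\subsetneq\bar V$ be a smooth closed subvariety having normal crossings with $D$. Let $\bar V'$ be the blow-up of $C$, with exceptional divisor $E$, and let $D'$ be the proper transform of $D$. Then
\[
\beta(\bar V',D'+E)=
\begin{cases}
\beta(\bar V,D) & \text{if }C\subset D,\\
\beta(\bar V,D)-\beta(C,D|_{C}) & \text{otherwise.}
\end{cases}
\]
\end{lem}

\begin{proof}
Let $c$ be the codimension of $C$ and let $J=\{i\in S:C\subset D_{i}\}$. For $I\subset S$, the intersection $C_{I}=C\cap D_{I}$ is smooth, of pure codimension $e=c-|I\cap J|$ in $D_{I}$, and depends only on $I\setminus J$.

If $e>0$, then $D_{I}'$ is the blow-up of $D_{I}$ along $C_{I}$, and $E\cap D_{I}'$ is a $\mathbb{P}^{e-1}$-bundle over $C_{I}$. If $e=0$, then $C_{I}$ is a union of components of $D_{I}$, the set $D_{I}'$ is isomorphic to the union of the other components, and $E\cap D_{I}'$ is empty. In both cases,
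\[
\langle D_{I}'\rangle-\langle E\cap D_{I}'\rangle=\langle D_{I}\rangle-\langle C_{I}\rangle.
\]
Summing with signs, we obtain
\[
\beta(\bar V',D'+E)=\beta(\bar V,D)-\sum_{I\subset S}(-1)^{|I|}\langle C_{I}\rangle.
\]
If $J$ contains an element $j$, the terms indexed by $I$ and $I\cup\{j\}$, for $j\notin I$, cancel. If $J$ is empty, the last sum is $\beta(C,D|_{C})$.
\end{proof}

\begin{prop}\label{prop:beta}
One can attach to every algebraic set $V$ an element $\beta(V)\in\mathcal{B}_{n}$, depending only on the isomorphism class of $V$, so that the following hold:
\begin{enumerate}
\item $\beta(V)=\langle V\rangle$ if $V$ is smooth and projective.
\item $\beta(V)=\beta(Z)+\beta(V\setminus Z)$ for every closed subset $Z\subset V$.
\item $\beta(V)\in\mathcal{B}_{n}^{d}$ if $\dim V\leq d$.
\item $\beta(Q\times\mathbb{A}^{1})=0$ and $\beta(Q\times\mathbb{G}_{m})=-\beta(Q)$ if $\dim Q\leq n-1$.
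\end{enumerate}
\end{prop}

\begin{proof}
For a smooth $k$-variety $V$, put $\beta(V)=\beta(\bar V,D)$. This is independent of the good completion by \S\ref{subsec:wf}(b) and the first case of Lemma \ref{lem:blowup}. Extend $\beta$ to smooth algebraic sets by summing over components. By \S\ref{subsec:wf}(a) and the second case of Lemma \ref{lem:blowup}, applied to the components of $Z$ one at a time, (2) holds when $V$ and $Z$ are smooth.

An arbitrary algebraic set has a filtration $V=V_{0}\supset V_{1}\supset\cdots\supset V_{r}=\emptyset$ by closed subsets with smooth strata $S_{i}=V_{i}\setminus V_{i+1}$. Put $\beta(V)=\sum_{i}\beta(S_{i})$. When $V$ is smooth this agrees with the previous definition, as one sees by removing the smooth closed subset $V_{r-1}$ and arguing by induction on $r$.

Given a second filtration, with strata $S_{j}'$, choose a filtration with smooth strata of each $S_{i}\cap S_{j}'$. The resulting pieces which lie in a given $S_{i}$ are the strata of a filtration of $S_{i}$, and likewise for $S_{j}'$. So both $\sum_{i}\beta(S_{i})$ and $\sum_{j}\beta(S_{j}')$ equal the sum of the values of $\beta$ on all the pieces. Thus $\beta$ is well defined. Concatenating filtrations of $V\setminus Z$ and of $Z$ proves (2). Assertions (1) and (3) are immediate from the definition.

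For (4), we may assume by (2) that $Q$ is a smooth variety, with good completion $(\bar Q,D)$. Using the completion $\bar Q\times\mathbb{P}^{1}$, we find
\[
\beta(Q\times\mathbb{A}^{1})=\sum_{I}(-1)^{|I|}\bigl(\langle D_{I}\times\mathbb{P}^{1}\rangle-\langle D_{I}\times\{\infty\}\rangle\bigr)=0.
\]
Removing $Q\times\{0\}$ gives the formula for $Q\times\mathbb{G}_{m}$.
\end{proof}

By noetherian induction, (2) implies that $\beta$ is additive over every finite partition into locally closed subsets.

\subsection{Actions of unipotent groups and of split tori}

\begin{prop}\label{prop:unip}
If a unipotent $k$-group $U$ acts linearly on an algebraic set $V$, then $\beta(V)=\beta(V^{U})$.
\end{prop}

\begin{proof}
Assume first that $U=\mathbb{G}_{a}$. By additivity, it suffices to show that $\beta(V)=0$ when $V^{U}=\emptyset$, and we may assume that $V$ is nonempty. The irreducible components of $V$ are stable. Apply Lemma \ref{lem:open}(1) to the complement in one component of all the others. This gives a nonempty stable open subset $V'\cong Q\times\mathbb{A}^{1}$ of $V$. We have $\beta(V')=0$ by Proposition \ref{prop:beta}(4), and $\beta(V\setminus V')=0$ by noetherian induction.

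In general we argue by induction on $\dim U$. Since $k$ has characteristic zero, a non-trivial $U$ has a central subgroup $N\cong\mathbb{G}_{a}$. If $V\subset\mathbb{P}(M)$, then $V^{N}\subset\mathbb{P}(M^{N})$, so $U/N$ acts linearly on $V^{N}$. Therefore
\[
\beta(V)=\beta(V^{N})=\beta\bigl((V^{N})^{U/N}\bigr)=\beta(V^{U}).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:torus}
If a split torus $T$ acts linearly on a nonempty algebraic set $V$ with modality $m$, then $\beta(V)\in\mathcal{B}_{n}^{m}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:open}(2) and noetherian induction, $V$ is a finite disjoint union of stable locally closed subsets $Q_{i}\times\mathbb{G}_{m}^{r_{i}}$ whose geometric orbits are the fibers over $Q_{i}$. In particular $\dim Q_{i}\leq m$. Proposition \ref{prop:beta} then gives
\[
\beta(V)=\sum_{i}(-1)^{r_{i}}\beta(Q_{i})\in\mathcal{B}_{n}^{m}.\qedhere
\]
\end{proof}

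\section{Smooth projective varieties with an action of a split group}

In this section, $G$ is a split connected linear algebraic $k$-group with Borel subgroup $B=T\ltimes U$, and $X$ is a smooth projective geometrically integral $k$-variety of dimension $n$.

\subsection{Proof of Theorem \ref{thm:A}}

Let $G$ act on $X$. The fixed locus $X^{U}$ is nonempty by Borel's fixed point theorem, and it is $T$-stable. We first bound the modality of this torus action.

\begin{lem}\label{lem:modality}
The modality of the action of $T$ on $X^{U}$ is at most the modality of the action of $G$ on $X$.
\end{lem}

\begin{proof}
We may assume that $k=\bar k$. Let $Y\subset X^{U}$ be an irreducible closed $T$-stable subset, and let $Z$ be the closure of $G\cdot Y$. Choose a dense $G$-stable open subset $Z_{0}\subset Z$ with a geometric quotient $\pi:Z_{0}\to Z_{0}/G$. Since $Z_{0}$ meets $G\cdot Y$ and is $G$-stable, it meets $Y$. By Lemma \ref{lem:open}(2), $Y\cap Z_{0}$ has a dense $T$-stable open subset $Q\times\mathbb{G}_{m}^{r}$ whose $T$-orbits are the fibers over $Q$.

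By Lemma \ref{lem:horo}, two points of $X^{U}$ in the same $G$-orbit are in the same $T$-orbit. Hence the restriction of $\pi$ to $Q\times\{1\}$ is injective on closed points, and
\[
\mathrm{trdeg}\,k(Y)^{T}=\dim Q\leq\dim Z_{0}/G=\mathrm{trdeg}\,k(Z)^{G}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Propositions \ref{prop:beta}(1) and \ref{prop:unip},
\[
\langle X\rangle=\beta(X)=\beta(X^{U}).
\]
By Proposition \ref{prop:torus} and Lemma \ref{lem:modality}, this element lies in $\mathcal{B}_{n}^{m}$. So (\ref{eq:filtration}) provides a $k$-variety $W$ of dimension $m$ such that $X$ is birational to $W\times\mathbb{P}_{k}^{n-m}$.

If there are finitely many geometric orbits, then $m=0$ and $W=\mathrm{Spec}(k')$ for a finite extension $k'$ of $k$. Since $X$ is geometrically integral, $k'=k$, which proves 1). Under the hypotheses of 2), $W$ is dominated by $X$, so it is unirational of dimension at most two. It is therefore rational, by the theorems of L\"uroth and Castelnuovo.
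\end{proof}

\subsection{Consequences and variants}

The same computation applies when the pieces of $X$ are homogeneous under unrelated groups, none of which needs to act on $X$.

\begin{cor}
Assume that $k=\bar k$ and that $X$ is a finite disjoint union of locally closed subsets, each isomorphic to a homogeneous space of some connected linear algebraic group. Then $X$ is rational.
\end{cor}

\begin{proof}
Let $O$ be one of these subsets. By Lemma \ref{lem:horo}, the fixed locus in $O$ of a maximal unipotent subgroup is either empty or isomorphic to $\mathbb{G}_{m}^{r}$ for some $r\geq0$. By Propositions \ref{prop:unip} and \ref{prop:beta}(4), $\beta(O)$ equals $0$ in the first case and $(-1)^{r}\langle\mathbb{P}^{n}\rangle$ in the second. So the basis element $\langle X\rangle$ of $\mathcal{B}_{n}$ is an integer multiple of the basis element $\langle\mathbb{P}^{n}\rangle$, and the two are equal.
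\end{proof}

\begin{example}
Non-reductive groups with finitely many orbits arise naturally as stabilizers. Assume that $k=\bar k$. Let $P\subset G$ be a parabolic subgroup, let $M$ be a $G$-module, and let $N\subset M$ be a $P$-submodule with finitely many $P$-orbits. Let $v$ be a point of the open $G$-orbit of $G\cdot N$, and consider
\[
X_{v}=\{gP\in G/P:\ g^{-1}v\in N\}.
\]
Varieties of this kind appear in the study of Springer fibers \cite{DLP88}. Being a general fiber of the projective morphism $G\times^{P}N\to G\cdot N$, the set $X_{v}$ is smooth and projective. The orbits of the stabilizer $G_{v}$ on $X_{v}$ correspond bijectively to the $P$-orbits in $N\cap G\cdot v$. So the identity component of $G_{v}$ has finitely many orbits on $X_{v}$, and every connected component of $X_{v}$ is rational by Theorem \ref{thm:A}.
\end{example}

Closed $G$-orbits correspond bijectively to $B$-fixed points. Under a positivity condition on the weights of $U$, only these orbits matter.

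\begin{prop}\label{prop:closed}
Let $G$ act on $X$. Assume that $T$ has a one-parameter subgroup $\lambda$ with $X^{\lambda}=X^{T}$ whose weights on the Lie algebra of $U$ are all non-negative. Then $X$ is birational to $W\times\mathbb{P}_{k}^{n-d}$ for some $k$-variety $W$ of dimension $d=\dim X^{B}$.
\end{prop}

\begin{proof}
Embed $X$ equivariantly in a space $\mathbb{P}(M)$ which it spans. Let $M'\subset M$ be the eigenspace of $\lambda$ of largest weight, and put $F=X\cap\mathbb{P}(M')$. Then $F$ is the component of $X^{\lambda}$ which contains $\lim_{t\to\infty}\lambda(t)x$ for general $x\in X$. By \cite{BB73} (see \cite{He81} for arbitrary base fields), $F$ is smooth, and a dense open subset of $X$ is a Zariski locally trivial affine space bundle over $F$. So $\langle X\rangle=\langle F\rangle$.

The hypothesis on the weights implies that $U$ preserves $M'$, hence $F$. Proposition \ref{prop:unip} gives $\langle F\rangle=\beta(F^{U})$. Since $F^{U}\subset X^{T}\cap X^{U}=X^{B}$, this element lies in $\mathcal{B}_{n}^{d}$, and (\ref{eq:filtration}) applies.
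\end{proof}

\begin{rem}\label{rem:carrell}
The hypothesis of Proposition \ref{prop:closed} holds when $G$ is reductive, where the conclusion is classical, and when $G$ is commutative. Over $\mathbb{C}$, the Zariski closure of the flow of a vector field having a zero is a connected commutative group. It is linear, because it acts faithfully on jets of high order at that zero, and its fixed locus is the zero set of the field. Carrell's conjecture, that $X$ is rational when this set is finite and nonempty, is thus a special case.

We do not know whether the hypothesis on the weights can be dropped from Proposition \ref{prop:closed}. Theorem \ref{thm:A} requires no such hypothesis.
\end{rem}

\section{Unipotent actions and non-split groups}

\subsection{Proof of Theorem \ref{thm:B}}

The following lemma reduces the second assertion to the first.

\begin{lem}\label{lem:unique}
Assume that $k=\bar k$. Let a connected linear algebraic group $G$ act on a smooth projective variety $X$ with a unique closed orbit. Let $x$ be a point of this orbit, let $P$ be its stabilizer, and let $R$ be the unipotent radical of $P$. Then $X^{R}=\{x\}$.
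\end{lem}

\begin{proof}
The group $P$ is parabolic, so it is connected and contains a Borel subgroup $B$ of $G$. Every $B$-fixed point of $X$ has a closed $G$-orbit, and $B$ has exactly one fixed point on $G/P$. Thus $X^{B}=\{x\}$.

Embed $X$ equivariantly in some $\mathbb{P}(M)$. Then $X^{R}=X\cap\mathbb{P}(M^{R})$, and $M^{R}$ is a module over the reductive group $P/R$. The line corresponding to $x$ therefore has a $P$-stable complement $M''$ in $M^{R}$. The projective set $X^{R}\cap\mathbb{P}(M'')$ is $B$-stable and does not contain $x$, so it is empty by Borel's fixed point theorem. Hence $X^{R}$ misses a hyperplane of $\mathbb{P}(M^{R})$ and is finite. Since $B$ is connected, it fixes every point of $X^{R}$, and so $X^{R}=\{x\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
1) By Proposition \ref{prop:unip}, we have $\langle X\rangle=\beta(X^{U})\in\mathcal{B}_{n}^{d}$, and the first claim follows from (\ref{eq:filtration}).

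If $X^{U}$ is smooth, with components $F_{1},\ldots,F_{r}$, then $\langle X\rangle=\sum_{i}\langle F_{i}\rangle$. Every term is a basis element of $\mathcal{B}_{n}$, so $r=1$ and $X$ is birational to $X^{U}\times\mathbb{P}_{k}^{n-d}$. This applies in particular when $X^{U}$ is finite. It is then a single closed point, whose residue field is $k$ because $X$ is geometrically integral.

2) Let $x$ be a $k$-point of the closed orbit. Its stabilizer is a $k$-subgroup of $G$, whose unipotent radical $R$ is defined over $k$ since $k$ is perfect. By Lemma \ref{lem:unique}, $X^{R}=\{x\}$. So $X$ is $k$-rational by 1).
\end{proof}

\begin{cor}
Let $Y$ be a smooth projective $\bar k$-variety whose connected automorphism group is linear. If the unipotent radical of this group has finitely many fixed points on $Y$, then every $k$-form of $Y$ is $k$-rational.
\end{cor}

\begin{proof}
For a $k$-form $X$ of $Y$, the formation of $\mathrm{Aut}^{0}(X)$ and of its unipotent radical commutes with base extension to $\bar k$. So Theorem \ref{thm:B}, 1) applies to $X$.
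\end{proof}

\subsection{Examples}

The first example shows that the finiteness hypothesis in Theorem \ref{thm:B} does not pass to one-dimensional subgroups. The other two show that smoothness and splitness cannot be omitted.

\begin{example}\label{ex:quadric}
For $n\geq3$, let $X\subset\mathbb{P}_{k}^{n+1}$ be the quadric $2x_{0}x_{n+1}=\sum_{i=1}^{n}x_{i}^{2}$. The commuting derivations
\[
\partial_{a}=x_{0}\sum_{i=1}^{n}a_{i}\frac{\partial}{\partial x_{i}}+\Bigl(\sum_{i=1}^{n}a_{i}x_{i}\Bigr)\frac{\partial}{\partial x_{n+1}},\qquad a\in k^{n},
\]
define an action of $\mathbb{G}_{a}^{n}$ on $X$ whose only fixed point is $[0:\cdots:0:1]$. However, the one-dimensional subgroup generated by $a\neq0$ fixes $X\cap\{x_{0}=\sum a_{i}x_{i}=0\}$, which has dimension at least $n-2$.
\end{example}

\begin{example}
By \cite{Sa84}, there is a finite group $\Gamma$, of order $N$ say, such that the field of invariants of its regular complex representation is not rational. Let $\Gamma$ permute the factors of $(\mathbb{P}_{\mathbb{C}}^{1})^{N}$ accordingly. The diagonal action of $\mathbb{G}_{a}$ by translations descends to $X=(\mathbb{P}_{\mathbb{C}}^{1})^{N}/\Gamma$. Its only fixed point is the image of $(\infty,\ldots,\infty)$, but $X$ is not rational. So Theorem \ref{thm:B} fails for varieties with quotient singularities.
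\end{example}

\begin{example}
The norm one torus of a biquadratic extension of $\mathbb{Q}$ is not $\mathbb{Q}$-rational, see \cite{Vo98}. Any of its smooth projective equivariant completions has a rational point and finitely many geometric orbits. So Theorem \ref{thm:A} fails for non-split groups.
\end{example}

\begin{thebibliography}{99}

\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{BB73} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

\bibitem{BB73b} A. Bia\l ynicki-Birula, \emph{On fixed point schemes of actions of multiplicative and additive groups}, Topology \textbf{12} (1973), 99--103.

\bibitem{Bi04} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

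\bibitem{Ca02} J. B. Carrell, \emph{Torus actions and cohomology}, Encyclopaedia Math. Sci., vol. 131, Springer, 2002, 83--158.

\bibitem{CL73} J. B. Carrell and D. I. Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. \textbf{21} (1973), 303--309.

\bibitem{DLP88} C. De Concini, G. Lusztig and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. \textbf{1} (1988), 15--34.

\bibitem{He81} W. H. Hesselink, \emph{Concentration under actions of algebraic groups}, Lecture Notes in Math., vol. 867, Springer, 1981, 55--89.

\bibitem{Hi64} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--326.

\bibitem{Hw96} J.-M. Hwang, \emph{Additive vector fields, algebraicity and rationality}, Math. Ann. \textbf{304} (1996), 757--767.

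\bibitem{KT19} M. Kontsevich and Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem{LL03} M. Larsen and V. A. Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{NO21} J. Nicaise and J. C. Ottem, \emph{A refinement of the motivic volume, and specialization of birational types}, in: Rationality of varieties, Progr. Math., vol. 342, Birkh\"auser, 2021.

\bibitem{PV94} V. L. Popov and E. B. Vinberg, \emph{Invariant theory}, in: Algebraic geometry IV, Encyclopaedia Math. Sci., vol. 55, Springer, 1994.

\bibitem{Ro56} M. Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem{Sa84} D. J. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. \textbf{77} (1984), 71--84.

\bibitem{Su74} H. Sumihiro, \emph{Equivariant completion. I, II}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28, and \textbf{15} (1975), 573--605.

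\bibitem{Vo98} V. E. Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}, Transl. Math. Monogr., vol. 179, Amer. Math. Soc., 1998.

\end{thebibliography}

\end{document}
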